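\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\bbH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\m}{\mathsf m}
\newcommand{\Sch}{\mathsf S}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Schwarzian field theory as a limit of\\ Liouville quantum gravity disks}
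\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Schwarzian field theory, which describes the boundary of Jackiw--Teitelboim gravity, is a limit of Liouville quantum gravity (LQG). Weight the unit boundary length $\gamma$-LQG disk by $e^{-\mu\cdot\mathrm{area}}$, and send $\gamma\to0$ with $\gamma^6\mu\to4\sigma^4/\pi^3$. We show that the parametrization of the boundary by quantum length converges in law, modulo M\"obius maps, to the random circle diffeomorphism given by the Schwarzian measure with coupling $\sigma^2$. This confirms for the disk, at the level of probability measures, a prediction of Saad--Shenker--Stanford and Mertens--Turiaci. The main step is an exact formula for correlations of boundary cross-ratios, valid for every $\gamma\in(0,2)$. We derive it from conformal welding and the mating of trees for surfaces with boundary.
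\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Fix $\gamma\in(0,2)$ and let $h$ be a variant of the Gaussian free field on a planar domain. Liouville quantum gravity (LQG) is the random geometry with formal metric tensor $e^{\gamma h}|dz|^2$. It has an area measure $\cA_h=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma h_\eps}d^2z$ and a boundary length measure $\nu_h=\lim_{\eps\to0}\eps^{\gamma^2/4}e^{\gamma h_\eps/2}|dz|$, where $h_\eps$ is a circle or semicircle average \cite{DS11}. Both measures are preserved by the change of coordinates $h\mapsto h\circ f+(\frac2\gamma+\frac\gamma2)\log|f'|$ for conformal $f$. A \emph{quantum surface} is a domain with a field, considered up to such changes.

The canonical quantum surface with one boundary component is the \emph{quantum disk} \cite{DMS21}. Ang and Gwynne \cite{AG21} extended the mating of trees theorem to it. They encoded the disk by a Brownian excursion in a cone of angle $\pi\gamma^2/4$, and used this to compute the law of its area. Their result is an input to the exact solution of boundary Liouville conformal field theory \cite{ARS,ARSZ}; see \cite{GRW26} for the conformal bootstrap in this setting.

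A second much studied model of two-dimensional quantum gravity is \emph{Jackiw--Teitelboim (JT) gravity}. Here the metric has curvature exactly $-1$ and only the boundary fluctuates. When the boundary is long, the remaining degree of freedom is a diffeomorphism of the circle modulo M\"obius maps, governed by the \emph{Schwarzian field theory} \cite{MSY16}. Its partition function and correlation functions were computed in the physics literature in \cite{SW17,MTV17}. Bauerschmidt, Losev and Wildemann \cite{BLW} constructed it as a finite measure, and Losev \cite{Los26} proved the formula for its non-crossing correlation functions.

Saad, Shenker and Stanford \cite{SSS19} proposed that JT gravity is a limit of Liouville gravity as $\gamma\to0$. Mertens and Turiaci \cite{MT21} supported this by taking limits of exact formulas, including those for the disk partition function and the boundary two- and three-point amplitudes. These formulas do not determine the law of the boundary, and to our knowledge the convergence of the random geometry has been open. The rigorous semiclassical analysis of \cite{LRV22} concerns a different regime, in which the limit is deterministic. Ang \cite{Ang26} has recently studied JT gravity as a scaling limit of a different model, random flat combinatorial disks.

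In this paper we prove that the boundary of the quantum disk converges to the Schwarzian field theory. The objects on the two sides look quite different. For each $\gamma$, the boundary length measure is singular and multifractal, and it comes from a field with long-range correlations. In the limit it has a continuous positive density, and the boundary parametrization has a logarithmic derivative which locally looks like Brownian motion.

\subsection{Main results}

Throughout the paper,
\[
\kappa=\gamma^2,\qquad \theta=\frac{\pi\gamma^2}{4},\qquad \T=\R/\mathbb Z .
\]
Arcs $[a,b]$ of a circle run counterclockwise from $a$ to $b$. An orientation-preserving homeomorphism $\varphi:\T\to\partial\D$ is \emph{normalized} if $\varphi(j/3)=e^{2\pi ij/3}$ for $j=0,1,2$. Every such homeomorphism can be normalized by post-composing with a unique M\"obius map of $\D$.

We first recall the limiting object from \cite{BLW}. Let $\xi$ be a Brownian bridge on $[0,1]$ from $0$ to $0$, with variance $\sigma^2$ per unit time. Let $\Theta$ be an independent uniform point of $[0,1]$, and set
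\[
\phi(t)=\Theta+\frac{\int_0^te^{\xi(s)}ds}{\int_0^1e^{\xi(s)}ds},\qquad \varphi=e^{2\pi i\phi}.
\]
Weight the law of $\varphi$ by $\exp\big(2\pi^2\sigma^{-2}\int_0^1\phi'(t)^2dt\big)$. The result is an infinite measure which is invariant under post-composition with M\"obius maps, and its quotient by Haar measure is finite. The \emph{Schwarzian measure} $\Sch_\sigma$ is this quotient, rescaled to have mass one. We regard it as a law on normalized $C^1$ diffeomorphisms.

Now let $(\D,h,x)$ be a unit boundary length quantum disk with one marked boundary point. For $\mu>0$, let $\P_{\gamma,\mu}$ be its law weighted by $e^{-\mu\cA_h(\D)}$ and rescaled to have mass one. The number $\mu$ is the \emph{cosmological constant}. Define $\varphi:\T\to\partial\D$ by $\nu_h([x,\varphi(t)])=t$, and choose the embedding in $\D$ for which $\varphi$ is normalized.

\begin{theorem}\label{thm-main}
Let $\sigma>0$, and suppose that $\mu=\mu(\gamma)$ satisfies
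\[
\lim_{\gamma\to0}\gamma^6\mu=\frac{4\sigma^4}{\pi^3}.
\]
Then as $\gamma\to0$, the law of $\varphi$ under $\P_{\gamma,\mu}$ converges weakly to $\Sch_\sigma$ in the uniform topology. Moreover, the joint moments of the logarithms of cross-ratios of $\varphi$ at fixed distinct times converge to those under $\Sch_\sigma$.
\end{theorem}

The exponent $6$ has the following heuristic explanation. The classical Liouville equation gives the disk curvature $-\pi\gamma^2\mu$, so its boundary has length $L=(\pi\gamma^2\mu)^{1/2}$ in units of the radius of curvature. Reparametrizing the boundary costs an action of order $1/(\gamma^2L)$. In the usual semiclassical regime $L$ is fixed, and the parametrization freezes. In Theorem~\ref{thm-main} we have $L\sim2\sigma^2/(\pi\gamma^2)$, so the cost is of order one. Our theorem concerns the boundary only; we do not prove that the metric in the interior becomes hyperbolic.

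Theorem~\ref{thm-main} will follow from an exact formula for fixed $\gamma$, which needs some notation. Let
\[
\m(dx,dy)=\frac{|dx|\,|dy|}{|x-y|^2}
\]
be the M\"obius invariant measure on ordered pairs of distinct points of $\partial\D$. Let $\m_\varphi$ be its pullback to $\T^2$ under $\varphi$. An \emph{$n$-rainbow} is a tuple $(\mathbf s,\mathbf t)=(s_1,\dots,s_n,t_1,\dots,t_n)$ of distinct points of a circle such that $s_n,\dots,s_1,t_1,\dots,t_n$ are in counterclockwise order. The chords $s_it_i$ cut the disk into $n+1$ faces, and these faces meet the circle in sets of lengths
\begin{equation}\label{eq-r}
r_0=|[s_1,t_1]|,\qquad r_j=|[s_{j+1},s_j]|+|[t_j,t_{j+1}]|\quad(0<j<n),\qquad r_n=|[t_n,s_n]| .
\end{equation}
For $k,k'\ge0$, define
\begin{gather*}
E_\theta(k)=\frac{\cosh(2\theta k)-1}{4\theta^2},\qquad \rho_\theta(k)=\frac{\sinh(2\theta k)}{\theta}\sinh(2\pi k),\\
v(k,k')=\frac1{2(\cosh2\pi k+\cosh2\pi k')},\qquad V_\theta(k,k')=\int_0^\infty v(k,p)\rho_\theta(p)v(p,k')\,dp .
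\end{gather*}
We allow $\theta=0$ by continuity, so $E_0(k)=k^2/2$ and $\rho_0(k)=2k\sinh(2\pi k)$. For $n\ge0$, let
\begin{equation}\label{eq-F}
F_n^\theta(r_0,\dots,r_n)=\int_{\R_+^{n+1}}\prod_{j=1}^nV_\theta(k_{j-1},k_j)\prod_{j=0}^n\rho_\theta(k_j)e^{-r_jE_\theta(k_j)}\,dk_j .
\end{equation}
For $T>0$ and an $n$-rainbow in $\T$, let
\[
\Phi_n^{\theta,T}(\mathbf s,\mathbf t)=T^{2n}\,\frac{F_n^\theta(Tr_0,\dots,Tr_n)}{F_0^\theta(T)} .
\]

\begin{thma}[\cite{Los26}]
Let $\varphi$ have law $\Sch_\sigma$. For $n\geq1$ and every measurable function $G\ge0$ on $n$-rainbows in $\T$,
\[
\E\int G(\mathbf s,\mathbf t)\prod_{i=1}^n\m_\varphi(ds_i,dt_i)=\int G\,\Phi_n^{0,\sigma^2}\,d\mathbf s\,d\mathbf t .
\]
\end{thma}

This is the case of Losev's formula in which the chords form a rainbow and each of his observables is squared. Indeed, the density of $\m_\varphi$ is $\pi^2\phi'(s)\phi'(t)/\sin^2(\pi(\phi(t)-\phi(s)))$. In his formula $V_0$ appears as a product of four Gamma functions; see Lemma~\ref{lem-V0}. Our second result says that the quantum disk obeys a deformation of Theorem~A.

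\begin{theorem}\label{thm-exact}
For each $\gamma\in(0,2)$ there are a constant $c_\gamma>0$ and deterministic M\"obius invariant functions $q_n^\gamma$ from $n$-rainbows in $\partial\D$ to $[0,1]$, with $q_1^\gamma=1$, such that the following holds. Let $\mu>0$ and $T=4\theta^2\sqrt{\mu/\sin\theta}$. Under $\P_{\gamma,\mu}$, for $n\ge1$ and every measurable $G\ge0$ on $n$-rainbows in $\T$,
\begin{equation}\label{eq-exact}
\E\int G(\mathbf s,\mathbf t)\,q_n^\gamma(\varphi(\mathbf s),\varphi(\mathbf t))\prod_{i=1}^n\m_\varphi(ds_i,dt_i)=c_\gamma^n\int G\,\Phi_n^{\theta,T}\,d\mathbf s\,d\mathbf t .
\end{equation}
As $\gamma\to0$, we have $c_\gamma\to1$ and $q_n^\gamma\to1$ locally uniformly.
\end{theorem}

The functions $q_n^\gamma$ are defined through Schramm--Loewner evolution (SLE) in Section~\ref{sec-rainbow}. The hypothesis on $\mu$ in Theorem~\ref{thm-main} is equivalent to $T\to\sigma^2$. The functions $E_\theta$ and $\rho_\theta$ are the energy and the density of states found in \cite{MT21}. The case $n=1$ of \eqref{eq-exact} corresponds to a special value of the boundary two-point function of \cite{FZZ00,ARSZ}. It is the formula for all $n$ that lets us identify the limit.

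\subsection{Proof outlines and paper structure}

The mating of trees describes lengths and areas, whereas $\varphi$ depends on the conformal structure. We connect the two by the strategy, developed in \cite{AHS24,ARS}, of computing conformal quantities through welding. Theorem~\ref{thm-exact} comes from three facts.
\begin{itemize}
\item A quantum disk with two boundary points sampled from $\m$ is a quantum disk of weight $2+\gamma^2$.
\item Such a surface is the conformal welding of an ordinary quantum disk and a \emph{layer} of weight $\gamma^2$, which covers one of the two boundary arcs. So we can remove the innermost chord of a rainbow by cutting off a layer.
\item A layer consists of two disks of weight $\gamma^2/2$. By the mating of trees, each of them is encoded by a Brownian excursion across a cone of angle $\theta$. The kernel $v$ arises from the Dirichlet problem in this cone.
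\end{itemize}

To deduce Theorem~\ref{thm-main}, we show that a layer has a negligible effect on the conformal structure when $\gamma$ is small. This gives $q_n^\gamma\to1$. The constant $c_\gamma$ comes from welding theorems which do not specify its value, and we bound it using the Ptolemy relation between cross-ratios. We then obtain tightness, and every subsequential limit satisfies the formula of Theorem~A up to a factor $c^n$. Finally, we show that this formula characterizes $\Sch_\sigma$ among all random homeomorphisms.

Section~\ref{sec-prelim} collects the results that we use and two lemmas on the integrals \eqref{eq-F}. Section~\ref{sec-cone} contains the Brownian computation, and Section~\ref{sec-exact} proves \eqref{eq-exact}. In Section~\ref{sec-thin} we study layers for small $\gamma$. In Section~\ref{sec-limit} we finish the proofs of both theorems.

\section{Preliminaries}\label{sec-prelim}

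We review the measure $\m$ in Section~\ref{sec-current}, and quantum disks in Sections~\ref{sec-disks} and~\ref{sec-areas}. Section~\ref{sec-F} treats the integrals $F_n^\theta$. We write $\doteq$ for equality up to a positive factor depending only on $\gamma$.

\subsection{The Liouville current}\label{sec-current}

The measure $\m$ is known in Teichm\"uller theory as the Liouville current \cite{Bon88}. By conformal invariance it defines a measure $\m_D$ for every Jordan domain $D$, and $\m_\bbH=dx\,dy/(x-y)^2$.

A \emph{box} is a set $B=[a,b]\times[c,d]$, where $a,b,c,d$ are distinct and in counterclockwise order. The arcs $[b,c]$ and $[d,a]$ are its \emph{gaps}, and its \emph{dual} is $B^\perp=[b,c]\times[d,a]$. Integration gives
\begin{equation}\label{eq-box}
\m(B)=\log\frac{|a-c|\,|b-d|}{|a-d|\,|b-c|}.
\end{equation}
In particular, two boxes of equal mass are related by a M\"obius map. Ptolemy's theorem reads
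\begin{equation}\label{eq-ptolemy}
e^{-\m(B)}+e^{-\m(B^\perp)}=1 .
\end{equation}
The same identity holds for $\m_\varphi$ and boxes in $\T^2$.

\subsection{Quantum disks and conformal welding}\label{sec-disks}

For $W\ge\gamma^2/2$, let $\cM(W)$ be the infinite measure on \emph{weight $W$ quantum disks} of \cite{DMS21,AHS23}. These are simply connected quantum surfaces with two marked boundary points, and hence with a left and a right boundary arc. We disintegrate over the quantum lengths of the two arcs, writing $\cM(W)=\iint\cM(W;\ell,r)\,d\ell\,dr$. We use only the following properties, and those in Section~\ref{sec-areas}.

\medskip\noindent\textbf{Weight two} \cite[Proposition A.8]{DMS21}, \cite{AHS23}. There is a measure $\QD$ on unmarked quantum disks such that $\cM(2)$ is obtained from $\QD$ by sampling two points from $\nu_h\otimes\nu_h$. As usual, sampling from a measure which is not a probability measure includes weighting by its mass. We have
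\begin{equation}\label{eq-QD}
\QD\doteq\int_0^\infty T^{-2-4/\gamma^2}\,\QD_T^\#\,dT .
\end{equation}
Here $\QD_T^\#$ is the law of the unit boundary length quantum disk with $\frac2\gamma\log T$ added to its field. This shift multiplies lengths by $T$ and areas by $T^2$. The marked point $x$ in the definition of $\P_{\gamma,\mu}$ is a sample from $\nu_h$.

\medskip\noindent\textbf{Conformal welding} \cite[Theorem 2.2]{AHS23}, building on \cite{She16,DMS21}. Let $W_1,W_2\ge\gamma^2/2$. Draw an independent $\SLE_\kappa(W_1-2;W_2-2)$ curve between the marked points of a sample from $\cM(W_1+W_2;\ell,r)$. Then the pair of quantum surfaces to the left and right of the curve has law
\begin{equation}\label{eq-weld}
C\int_0^\infty\cM(W_1;\ell,u)\times\cM(W_2;u,r)\,du ,
\end{equation}
where $C>0$ depends only on $\gamma,W_1,W_2$. The curve has quantum length $u$ and zero quantum area.

\medskip\noindent\textbf{Uniform embedding} \cite[Theorem 1.2 and Section 2]{AHS24}. For $\beta<\frac2\gamma+\frac\gamma2$, let $\mathrm{LF}^{\beta}$ be the Liouville field on $\bbH$ with boundary insertions of size $\beta$ at $0$ and $\infty$. For $\beta=0$ this is the Liouville field without insertions.
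\begin{enumerate}
\item[(U1)] Embed a sample from $\QD$ in $\bbH$, and change coordinates by an independent sample from Haar measure on $\mathrm{PSL}(2,\R)$. The resulting field has law $\doteq\mathrm{LF}^0$.
\item[(U2)] Let $W>\gamma^2/2$. Embed a sample from $\cM(W)$ in $(\bbH,0,\infty)$, and change coordinates by an independent sample from Haar measure on dilations. The law of the resulting field is a constant multiple of $\mathrm{LF}^\beta$, where $\beta=\gamma+(2-W)/\gamma$.
\end{enumerate}

\subsection{Quantum areas from the mating of trees}\label{sec-areas}

The variance of the Brownian motion in the mating of trees is $2/\sin\theta$ \cite{ARS}. With this value, the area formula of \cite{AG21} says that the area of the unit boundary length quantum disk has density
\begin{equation}\label{eq-area}
\doteq\ t^{-1-4/\gamma^2}\exp\Big(-\frac1{4t\sin\theta}\Big),\qquad t>0 .
\end{equation}

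Let $\cC_\theta=\{z:0<\arg z<\theta\}$. For $z,w\in\partial\cC_\theta\setminus\{0\}$, let $\mathbf n(z,w)$ be the unnormalized measure on Brownian excursions in $\cC_\theta$ from $z$ to $w$ \cite{LW04}. Write $\tau$ for the duration of an excursion. By \cite[Section 7]{AHS23},
\begin{equation}\label{eq-excursion}
\text{law of the area under }\cM(\tfrac{\gamma^2}2;u,r)\ \doteq\ \text{law of }\frac{\tau}{2\sin\theta}\text{ under }\mathbf n(re^{i\theta},u).
\end{equation}
This excursion is the part of the Brownian path of \cite{AG21} traced before the space-filling curve reaches a given boundary point.

\subsection{The integrals $F_n^\theta$}\label{sec-F}

The first lemma matches our notation with that of \cite{Los26}.

\begin{lemma}\label{lem-V0}
For $k\neq k'$,
\[
V_0(k,k')=\frac{k^2-k'^2}{4(\cosh2\pi k-\cosh2\pi k')}=\frac1{8\pi^2}\prod_{\pm,\pm}\Gamma(1\pm ik\pm ik').
\]
\end{lemma}
\begin{proof}
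Put $a=\cosh2\pi k$, $a'=\cosh2\pi k'$ and $y=\cosh2\pi p$. By partial fractions and integration by parts,
\[
V_0(k,k')=\frac1{2(a-a')}\int_0^\infty p\sinh(2\pi p)\Big(\frac1{y+a'}-\frac1{y+a}\Big)dp=\frac1{4\pi(a-a')}\int_0^\infty\log\frac{y+a}{y+a'}\,dp .
\]
The $k$-derivative of the last integral is $\int_0^\infty2\pi\sinh(2\pi k)(y+a)^{-1}dp=2\pi k$. Hence this integral equals $\pi(k^2-k'^2)$. The second equality follows from $\Gamma(1+ix)\Gamma(1-ix)=\pi x/\sinh\pi x$.
\end{proof}

\begin{lemma}\label{lem-F}
Let $\eps>0$ and $n\ge0$. On the set
\[
0\le\theta\le\frac1{4n+2},\qquad r_0,r_n\ge\eps,\qquad r_1,\dots,r_{n-1}\ge0,
\]
the function $F_n^\theta(r_0,\dots,r_n)$ is positive and jointly continuous in $(\theta,r_0,\dots,r_n)$. It is bounded there by $C^{n+1}(2n+1)!$, where $C$ depends only on $\eps$.
\end{lemma}
\begin{proof}
We have $E_\theta(p)\ge p^2/2$ and $\rho_\theta(p)\le2pe^{2\theta p}\sinh2\pi p$. This settles the case $n=0$.

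For $n\ge1$, insert the definition of $V_\theta$ in \eqref{eq-F}. This gives an integral over $p_0,\dots,p_{2n}$, with $p_{2j}=k_j$, which has one factor $\rho_\theta(p_i)$ for each $i$ and one factor $v(p_{i-1},p_i)$ for each $i\ge1$. Note that
\[
\sqrt{\sinh2\pi p\,\sinh2\pi p'}\ v(p,p')=\frac{\sqrt{\sinh2\pi p\,\sinh2\pi p'}}{4\cosh\pi(p+p')\cosh\pi(p-p')}\le\frac12e^{-\pi|p-p'|}.
\]
Let $\Delta=\sum_{i=1}^{2n}|p_i-p_{i-1}|$ and $S=p_0+\Delta$, so that every $p_i\le S$. The integrand is at most
\[
2S^{2n+1}e^{2\theta(2n+1)S}\,e^{-\pi\Delta}\,e^{\pi p_0-\eps p_0^2/2}\,e^{\pi p_{2n}-\eps p_{2n}^2/2}\le C_\eps(2n+1)!\,e^{-(\pi-2)\Delta}\,e^{(\pi+2)p_0-\eps p_0^2/2}.
\]
Here we used $S^{2n+1}\le(2n+1)!\,e^S$ and $2\theta(2n+1)\le1$. Integrating gives the bound, and dominated convergence gives continuity.
\end{proof}

\section{Quantum disks with a cosmological constant}\label{sec-cone}

We now express the weighted masses of three kinds of quantum disks through the functions in \eqref{eq-F}. In this section and the next we fix
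\[
\mu_*=\frac{\sin\theta}{16\theta^4},\qquad \omega=\sqrt{\frac{\mu_*}{\sin\theta}}=\frac1{4\theta^2},\qquad \lambda=\frac\pi\theta=\frac4{\gamma^2},\qquad \cE(k)=\omega\cosh(2\theta k)=\omega+E_\theta(k).
\]
A star on a measure on quantum surfaces denotes weighting by $e^{-\mu_*\cdot\mathrm{area}}$. We write $|\cdot|$ for total mass.

\begin{lemma}\label{lem-Z}
There is a constant $C_0=C_0(\gamma)>0$ such that $|\cM^*(2;\ell,r)|=C_0e^{-\omega T}F_0^\theta(T)$, where $T=\ell+r$.
\end{lemma}
\begin{proof}
By \eqref{eq-QD}, $|\cM(2;\ell,r)|\doteq T^{-1-\lambda}$. By \eqref{eq-area} and scaling, the mean of $e^{-\mu_*\cdot\mathrm{area}}$ under $\QD_T^\#$ is $\doteq T^\lambda K_\lambda(\omega T)$, where $K_\lambda$ is the modified Bessel function. Integration by parts gives
\[
\frac{K_\lambda(\omega T)}T=\frac1T\int_0^\infty e^{-\omega T\cosh s}\cosh(\lambda s)\,ds=\frac\omega\lambda\int_0^\infty e^{-\omega T\cosh s}\sinh s\,\sinh(\lambda s)\,ds .
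\]
Substitute $s=2\theta k$, so that $\lambda s=2\pi k$.
\end{proof}

\begin{lemma}\label{lem-half}
For $r>0$ and $k'\ge0$,
\[
\int_0^\infty|\cM^*(\tfrac{\gamma^2}2;u,r)|\,e^{-u\cE(k')}\,du\doteq\int_0^\infty\rho_\theta(k)\,v(k,k')\,e^{-r\cE(k)}\,dk .
\]
\end{lemma}
\begin{proof}
Let $t=2\theta k'$. Let $B$ be a planar Brownian motion, with exit time $\tau$ from $\cC_\theta$, and define
\[
w(z)=\E_z\big[e^{-\omega^2\tau/2}\,e^{-\omega|B_\tau|\cosh t};\ B_\tau\in\R_+\big].
\]
We have $\mu_*/(2\sin\theta)=\omega^2/2$. So by \eqref{eq-excursion} and the definition of the excursion measure, the left side of the lemma is $\doteq$ the inward normal derivative of $w$ at $re^{i\theta}$.

The function $w$ is the unique bounded solution of $\Delta w=\omega^2w$ in $\cC_\theta$ which equals $e^{-\omega u\cosh t}$ at $u\in\R_+$ and vanishes on the other side of the cone. We find it by a Sommerfeld-type integral. Let
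\[
f(r,s)=e^{-\omega r\cosh s},\qquad \Pi(s,\vartheta)=\frac1{2\theta}\,\frac{\sin\lambda\vartheta}{\cosh\lambda s-\cos\lambda\vartheta}.
\]
Then $\Pi$ is the Poisson kernel for the lower side of the strip $\R\times(0,\theta)$, and
\[
\partial_r^2f+r^{-1}\partial_rf-r^{-2}\partial_s^2f=\omega^2f .
\]
Since $\partial_\vartheta^2\Pi=-\partial_s^2\Pi$, two integrations by parts show that $\int_\R f(r,s)\Pi(s-t,\vartheta)\,ds$ solves $\Delta w=\omega^2w$ in the polar coordinates $(r,\vartheta)$. It is bounded and has the required boundary values, so it equals $w(re^{i\vartheta})$. The normal derivative is therefore
\begin{align*}
-\frac1r\partial_\vartheta w\Big|_{\vartheta=\theta}
&=\frac{\lambda}{2\theta r}\int_\R\frac{e^{-\omega r\cosh s}}{\cosh\lambda(s-t)+1}\,ds
=\frac{\omega}{2\theta}\int_\R e^{-\omega r\cosh s}\sinh s\,\tanh\frac{\lambda(s-t)}2\,ds\\
&=\frac\omega\theta\int_0^\infty e^{-\omega r\cosh s}\,\frac{\sinh s\,\sinh\lambda s}{\cosh\lambda s+\cosh\lambda t}\,ds .
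\end{align*}
The second equality is an integration by parts, and the third combines $s$ with $-s$. Substitute $s=2\theta k$ to conclude.
\end{proof}

\begin{corollary}\label{cor-layer}
For $r>0$ and $k'\ge0$,
\[
\int_0^\infty|\cM^*(\gamma^2;u,r)|\,e^{-u\cE(k')}\,du\doteq\int_0^\infty\rho_\theta(k)\,V_\theta(k,k')\,e^{-r\cE(k)}\,dk .
\]
\end{corollary}
\begin{proof}
Area is additive under welding, so \eqref{eq-weld} gives
\[
|\cM^*(\gamma^2;u,r)|\doteq\int_0^\infty|\cM^*(\tfrac{\gamma^2}2;u,u')|\,|\cM^*(\tfrac{\gamma^2}2;u',r)|\,du' .
\]
Apply Lemma~\ref{lem-half} to the integral over $u$, and then to the integral over $u'$.
\end{proof}

\section{An exact formula for rainbows}\label{sec-exact}

This section proves \eqref{eq-exact}. We treat a single chord in Section~\ref{sec-one}, define $q_n^\gamma$ in Section~\ref{sec-rainbow}, and carry out an induction on the number of chords in Section~\ref{sec-induct}.

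\subsection{Two points sampled from the Liouville current}\label{sec-one}

Write $\QD\otimes\m$ for the measure on doubly marked surfaces obtained by sampling $(D,h)$ from $\QD$ and then $(x,y)$ from $\m_D$.

\begin{lemma}\label{lem-weight}
We have $\QD\otimes\m\doteq\cM(2+\gamma^2)$.
\end{lemma}
\begin{proof}
For distinct $x,y\in\partial\bbH$, choose measurably a M\"obius map $f_{x,y}$ of $\bbH$ with $x\mapsto0$ and $y\mapsto\infty$. Sample $(x,y)$ from $\m_\bbH$, and sample a dilation $a$ from Haar measure. The law of $a\circ f_{x,y}$ is invariant under right multiplication, because $\m_\bbH$ is M\"obius invariant. Hence it is a Haar measure on $\mathrm{PSL}(2,\R)$.

By (U1), if we embed $\QD\otimes\m$ in $(\bbH,0,\infty)$ and apply a Haar dilation, the field has law $\doteq\mathrm{LF}^0$. By (U2), the same is true of $\cM(2+\gamma^2)$, since $W=2+\gamma^2$ gives $\beta=0$. Now restrict both laws to the event that the point which bisects the quantum length of $\R_+$ lies in $[1,e]$. For every surface, this selects a set of dilations of Haar measure one. Forgetting the embedding gives the lemma.
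\end{proof}

\subsection{Layers and the weights $q_n^\gamma$}\label{sec-rainbow}

Let $D$ be a Jordan domain and let $x,y\in\partial D$ be distinct. Let $\eta$ be an $\SLE_\kappa(0;\kappa-2)$ curve in $D$ from $x$ to $y$. It is simple and meets $\partial D$ only at its endpoints, since both weights exceed $\kappa/2-2$ \cite{MS16}. The \emph{layer} is the component of $D\setminus\eta$ to the right of $\eta$; it borders the arc $[x,y]$. We call the other component $D'$.

\begin{definition}\label{def-rainbow}
Define measures $\m_D^n$ on $n$-rainbows in $\partial D$ as follows. Let $\m_D^1=\m_D$. For $n\ge2$, sample $(x_1,y_1)$ from $\m_D$, and cut off a layer between these points to get $D'$. Then sample $(x_i,y_i)_{2\le i\le n}$ from $\m_{D'}^{n-1}$, restricted to the event that $x_n,\dots,x_1,y_1,\dots,y_n$ are in counterclockwise order on $\partial D'$.
\end{definition}

On this event all $2n$ points lie on $\partial D$. The measures $\m_D^n$ are conformally invariant. To compute their densities, take $(D,x_1,y_1)=(\bbH,0,\infty)$ and let $\psi:D'\to\bbH$ be a conformal map which fixes $0$ and $\infty$. On pairs of negative reals, the density of $\m_{D'}$ with respect to $\m_\bbH$ is
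\begin{equation}\label{eq-R}
R(x,y)=\frac{\psi'(x)\psi'(y)(x-y)^2}{(\psi(x)-\psi(y))^2}.
\end{equation}
This is a ratio of boundary Poisson kernels. It equals the probability that a Brownian excursion in $\bbH$ from $x$ to $y$ avoids $\eta$, so $R\le1$. By induction, $\m_D^n=q_n^\gamma\prod_i\m_D(dx_i,dy_i)$ on $n$-rainbows, where $q_1^\gamma=1$ and
\begin{equation}\label{eq-q}
q_n^\gamma(\mathbf x,\mathbf y)=\E\Big[q_{n-1}^\gamma\big((\psi(x_i))_{i\ge2},(\psi(y_i))_{i\ge2}\big)\prod_{i=2}^nR(x_i,y_i)\Big]
\end{equation}
in the normalization $x_1=0$, $y_1=\infty$. These functions are M\"obius invariant and take values in $[0,1]$.

\subsection{The joint law of the arc lengths}\label{sec-induct}

\begin{proposition}\label{prop-lengths}
There is a constant $c_\gamma>0$ with the following property. Sample a surface from $\QD^*$, and then an $n$-rainbow from $\m^n$. The quantum lengths of the $2n$ boundary arcs between consecutive points have joint density
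\[
f_n=C_0\,c_\gamma^n\,e^{-\omega(r_0+\dots+r_n)}F_n^\theta(r_0,\dots,r_n),
\]
where $r_0,\dots,r_n$ are defined by \eqref{eq-r} using quantum length.
\end{proposition}
\begin{proof}
Let $f_0(T)=C_0e^{-\omega T}F_0^\theta(T)$. Sample a surface from $\QD^*$, then $(x_1,y_1)$ from $\m$, and then the curve $\eta$ of Definition~\ref{def-rainbow}. By Lemma~\ref{lem-weight} and \eqref{eq-weld} with $(W_1,W_2)=(2,\gamma^2)$, the pair consisting of $D'$ and the layer has law
\begin{equation}\label{eq-cut}
\doteq\iiint\cM^*(2;\ell,u)\times\cM^*(\gamma^2;u,r_0)\,d\ell\,du\,dr_0 .
\end{equation}
Let $P(u,r)$ be $|\cM^*(\gamma^2;u,r)|$ times the constant implicit in \eqref{eq-cut}. By Corollary~\ref{cor-layer}, there is $c_\gamma>0$ such that
\begin{equation}\label{eq-P}
\int_0^\infty P(u,r_0)e^{-u\cE(k_1)}\,du=c_\gamma\int_0^\infty\rho_\theta(k_0)V_\theta(k_0,k_1)e^{-r_0\cE(k_0)}\,dk_0 .
\end{equation}

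For $n=1$ we have $\ell=r_1$. By Lemma~\ref{lem-Z}, the density of $(r_0,r_1)$ is $\int P(u,r_0)f_0(u+r_1)\,du$. This equals $f_1$ by \eqref{eq-P}.

Let $n\ge2$. The remaining points are sampled from $\m_{D'}^{n-1}$, which depends only on the surface $D'$. Under $\cM^*(2)$, this surface is a sample from $\QD^*$ with $x_1,y_1$ sampled from quantum length. By Tonelli's theorem we may sample the $(n-1)$-rainbow first and $x_1,y_1$ afterwards. The ordering constraint says that $x_1$ and $y_1$ split the innermost arc $[x_2,y_2]$ of $\partial D'$ into three arcs, of lengths $a$, $u$ and $b$. The middle arc is $\eta$. By the induction hypothesis, the $2n$ arc lengths on $\partial D'$ have density $f_{n-1}(a+u+b,r_2,\dots,r_n)$.

Attaching the layer replaces the arc of length $u$ by an arc of length $r_0$, and $r_1=a+b$. So the arc lengths on $\partial D$ have density
\[
\int_0^\infty P(u,r_0)\,f_{n-1}(u+r_1,r_2,\dots,r_n)\,du .
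\]
In the integral defining $f_{n-1}$, the first argument appears only through $e^{-(u+r_1)\cE(k_1)}$. Thus \eqref{eq-P} shows that the last display equals $f_n$.
\end{proof}

\begin{proof}[Proof of \eqref{eq-exact}]
By scaling, $\P_{\gamma,\mu}$ is the law of a disk of boundary length $T$ weighted by $e^{-\mu_*\cdot\mathrm{area}}$, where $\mu=\mu_*T^2$. This is the value of $T$ in the statement.

Under $\QD^*$ the total boundary length has density $f_0(T)/T$, by Lemma~\ref{lem-Z}. In the setting of Proposition~\ref{prop-lengths}, add a root sampled from the probability measure $\nu_h/T$. Then $T$ and the positions of the $2n$ points in $\R/T\mathbb Z$ have joint density $f_n/T$. After dividing the positions by $T$, the density becomes $T^{2n}f_n/T$. Its ratio to $f_0(T)/T$ is $c_\gamma^n\Phi_n^{\theta,T}$. This proves \eqref{eq-exact} for each $G$ and almost every $T$.

Up to factors which are positive and continuous in $T$, the two sides of \eqref{eq-exact} are
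\[
\E^{\#}\Big[e^{-\mu_*T^2\cA_h(\D)}\int G\,q_n^\gamma\prod_i\m_\varphi(ds_i,dt_i)\Big]\quad\text{and}\quad\int G\,F_n^\theta(Tr_0,\dots,Tr_n)\,d\mathbf s\,d\mathbf t ,
\]
where $\E^\#$ refers to the unweighted unit boundary length disk. Both are right-continuous functions of $T$ with values in $[0,\infty]$, by monotone convergence. Hence the identity holds for every $T$.
\end{proof}

\section{Layers are thin when $\gamma$ is small}\label{sec-thin}

Here we show that $q_n^\gamma\to1$. We also prove a lower bound on the $\m^n$-mass of a large box, which will give uniform integrability. The quantum disk plays no role in this section.

\begin{lemma}\label{lem-thin}
Let $K>1$, and let $R$ be as in \eqref{eq-R}. As $\gamma\to0$, the infimum of $R$ over $[-K,-1/K]^2$ tends to $1$ in probability.
\end{lemma}
\begin{proof}
Let $(g_t)$ be the Loewner maps of $\eta$, and let $W$ be the driving function. The Bessel process associated with a force point of weight $\kappa-2$ has dimension $3$. Thus
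\[
W_t=\int_0^t\frac{2\,ds}{D_s}-D_t,\qquad dW_t=\sqrt\kappa\,dB_t+\frac{2-\kappa}{D_t}\,dt ,
\]
where $D/\sqrt\kappa$ is a three-dimensional Bessel process started from $0$. For $x<0$, put $X_t^x=W_t-g_t(x)>0$.

The probability that an excursion from $x$ to $y$ avoids $\eta[0,t]$ is given by \eqref{eq-R} with $g_t$ in place of $\psi$. Differentiating its logarithm with the Loewner equation, and sending $t\to\infty$, we get
\[
-\log R(x,y)=2\int_0^\infty\Big(\frac1{X_t^x}-\frac1{X_t^y}\Big)^2dt .
\]
Let $X=X^{-1/K}$. For $x,y\in[-K,-1/K]$ we have $X^x,X^y\ge X$ and $|X^x-X^y|\le|x-y|\le K$. So it suffices to prove that $\int_0^\infty X_t^{-4}dt\to0$ in probability.

We have $dX_t=dW_t+2X_t^{-1}dt$. By It\^o's formula, the drift of $X_t^{-2}$ is
\[
-\frac{2(2-\kappa)}{D_tX_t^3}-\frac{4-3\kappa}{X_t^4}\le-\frac1{X_t^4}\qquad\text{for }\kappa\le1 .
\]
Hence $X_t^{-2}+\int_0^tX_s^{-4}ds$ is a nonnegative supermartingale. For each $\delta>0$, the conditional mean of $\int_\delta^\infty X_t^{-4}dt$ given the curve up to time $\delta$ is therefore at most $X_\delta^{-2}$.

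Since $g_t(x)\le x$ for $x<0$, we have $X_t\ge1/K+W_t$. As $\kappa\to0$, both $\sup_{t\le\delta}D_t\to0$ and $\int_0^\delta D_s^{-1}ds\to\infty$ in probability. The second limit, together with the first, gives $X_\delta\to\infty$, so $\int_\delta^\infty X_t^{-4}dt\to0$ in probability. The first also gives $\int_0^\delta X_t^{-4}dt\le(2K)^4\delta$ with probability tending to one. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-q}
For each $n$, we have $q_n^\gamma\to1$ as $\gamma\to0$, uniformly on compact sets of $n$-rainbows.
\end{lemma}
\begin{proof}
We use induction and \eqref{eq-q}. Given a compact set of $n$-rainbows, we may normalize them so that $x_1=0$, $y_1=\infty$, and the other points are uniformly separated and lie in some interval $[-K,-1/K]$. By Lemma~\ref{lem-thin}, the product in \eqref{eq-q} tends to $1$ in probability, uniformly over these configurations.

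On the event that $R\ge1/2$ on $[-K,-1/K]^2$, the map $\psi$ changes the mass of every box in $[-K,-1/K]^2$ by a factor in $[1/2,1]$. By \eqref{eq-box}, the cross-ratios of the points $\psi(x_i),\psi(y_i)$, $i\ge2$, then stay away from their degenerate values. So these points form an $(n-1)$-rainbow in a fixed compact set, modulo M\"obius maps. The induction hypothesis applies to the first factor in \eqref{eq-q}.
\end{proof}

For a box $B$, consider the $\m^n$-mass of the rainbows with $(x_i,y_i)\in B$ for all $i$. By M\"obius invariance it is a function of $\m(B)$, which we denote by $N_n^\gamma(\m(B))$. The function $N_n^\gamma$ is nondecreasing, and $N_1^\gamma(m)=m$. By Lemma~\ref{lem-q},
\begin{equation}\label{eq-Npos}
\liminf_{\gamma\to0}N_n^\gamma(m)>0\qquad\text{for every }m>0 .
\end{equation}

\begin{lemma}\label{lem-N}
There are constants $\gamma_0>0$ and $a_n,m_n>0$ such that $N_n^\gamma(m)\ge a_nm^n$ whenever $\gamma<\gamma_0$ and $m\ge m_n$.
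\end{lemma}
\begin{proof}
By Lemma~\ref{lem-thin}, we can choose $\gamma_0$ so that for $\gamma<\gamma_0$ the event $\{R\ge1/2\text{ on }[-3,-1/2]^2\}$ has probability at least $1/2$. Let $B=[a,b]\times[c,d]$ have mass $m>4$. By Definition~\ref{def-rainbow},
\begin{equation}\label{eq-Nrec}
N_n^\gamma(m)=\int_B\E\big[N_{n-1}^\gamma(\m_{D'}(B_{x,y}))\big]\,\m(dx,dy),\qquad B_{x,y}=[a,x]\times[y,d].
\end{equation}

We first find many pairs $(x,y)$ for which $B_{x,y}$ is large. Take $D=\bbH$ and $B=[-e^{2s},-1]\times[1,e^{2s}]$, so that $m=2\log\cosh s$. The boxes $[-e^s,-1]\times[1,e^s]$ and $[-e^{2s},-e^s]\times[e^s,e^{2s}]$ both have mass $2\log\cosh(s/2)\ge m/2-1$. If $(x,y)$ lies in the first box, then $B_{x,y}$ contains the second.

Next, fix such a pair and put $m'=\m(B_{x,y})\ge m/2-1>1$. Change coordinates so that $x=0$, $y=\infty$ and $B_{x,y}=[-1,0]\times[-\infty,-u]$. Then $m'=\log\frac u{u-1}$, and so $1<u<2$. The smaller box $[-1,-1/2]\times[-3,-u]$ has mass
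\[
\log\frac{4(u-1/2)}{5(u-1)}\ge m'-1 .
\]
By the choice of $\gamma_0$, with probability at least $1/2$ we have $\m_{D'}(B_{x,y})\ge(m'-1)/2\ge m/4-1$. Now \eqref{eq-Nrec} gives
\[
N_n^\gamma(m)\ge\tfrac12\,(m/2-1)\,N_{n-1}^\gamma(m/4-1),
\]
and the lemma follows by induction.
\end{proof}

\section{The Schwarzian measure as a limit}\label{sec-limit}

Fix $\sigma>0$ and let $\mu=\mu(\gamma)$ be as in Theorem~\ref{thm-main}, so that $T\to\sigma^2$. We write $\varphi_\gamma$ for a sample of $\varphi$ from $\P_{\gamma,\mu}$, and $\m_\gamma=\m_{\varphi_\gamma}$. Section~\ref{sec-tight} establishes tightness, Section~\ref{sec-char} characterizes $\Sch_\sigma$, and Section~\ref{sec-end} combines the two.

\subsection{Moment bounds and tightness}\label{sec-tight}

Let $B=I\times J$ be a box in $\T^2$ whose gaps have length at least $\eps$. Every rainbow with all its chords in $B$ has $r_0,r_n\ge\eps$. So \eqref{eq-exact} and Lemma~\ref{lem-F} give
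\begin{equation}\label{eq-moment}
\E\,N_n^\gamma(\m_\gamma(B))\le C\,c_\gamma^n\,|I|^n|J|^n
\end{equation}
for all small $\gamma$. The constant $C$ and the threshold for $\gamma$ do not depend on $B$, given $n$ and $\eps$.

\begin{lemma}\label{lem-c}
We have $0<\liminf_{\gamma\to0}c_\gamma\le\limsup_{\gamma\to0}c_\gamma<\infty$.
\end{lemma}
\begin{proof}
Let $B=[0,\frac14]\times[\frac12,\frac34]$. By \eqref{eq-ptolemy}, $\m_\gamma(B)+\m_\gamma(B^\perp)\ge\log4$. Taking expectations and using \eqref{eq-moment} with $n=1$ gives the lower bound.

For the upper bound, divide each side of $B$ into $p$ equal arcs, numbered counterclockwise. This gives $p^2$ boxes $B_{ij}$. Call $B_{ij}$ \emph{heavy} if $\m_\gamma(B_{ij})>m_*:=\max(m_2,\log2)$. If $i<i'$ and $j<j'$, then $B_{i'j'}\subset B_{ij}^\perp$, so by \eqref{eq-ptolemy} these two boxes are not both heavy. Each diagonal $\{j-i=\text{const}\}$ thus contains at most one heavy box, and there are fewer than $2p$ heavy boxes in total. By Cauchy--Schwarz and Lemma~\ref{lem-N},
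\[
\m_\gamma(B)\le p^2m_*+\Big(\frac{2p}{a_2}\sum_{i,j}N_2^\gamma(\m_\gamma(B_{ij}))\Big)^{1/2}.
\]
By \eqref{eq-moment} and Jensen's inequality, $\E\,\m_\gamma(B)\le p^2m_*+C'c_\gamma p^{-1/2}$, where $C'$ does not depend on $p$ or $\gamma$. On the other hand, \eqref{eq-exact} with $n=1$ and Lemma~\ref{lem-F} give $\E\,\m_\gamma(B)\ge ac_\gamma$ for some $a>0$ and all small $\gamma$. Choosing $p$ with $C'p^{-1/2}\le a/2$, we get $c_\gamma\le2p^2m_*/a$.
\end{proof}

Lemmas~\ref{lem-N} and~\ref{lem-c}, together with \eqref{eq-moment}, show that
\begin{equation}\label{eq-UI}
\limsup_{\gamma\to0}\E\,\m_\gamma(B)^n<\infty\qquad\text{for every box $B$ and every $n$.}
\end{equation}

\begin{lemma}\label{lem-tight}
Along any sequence $\gamma\to0$, the laws of $\varphi_\gamma$ are tight in the uniform topology. Every subsequential limit is a.s.\ a normalized homeomorphism.
\end{lemma}
\begin{proof}
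Divide $\T$ into the arcs $I=[\frac i{6p},\frac{i+1}{6p}]$. For each $I$, one of the three arcs $J=[\frac j3,\frac{j+1}3]$ is at distance at least $1/6$ from $I$. Since $\varphi_\gamma$ is normalized, $\varphi_\gamma(J)$ has length $2\pi/3$, and so
\[
\m_\gamma(I\times J)\ge\tfrac14\cdot\tfrac{2\pi}3\,|\varphi_\gamma(I)|\ge\tfrac12|\varphi_\gamma(I)| .
\]
Fix $\delta>0$. We apply Markov's inequality to \eqref{eq-moment} with $n=2$, and use \eqref{eq-Npos} and Lemma~\ref{lem-c}. This gives $\limsup_{\gamma\to0}\P[|\varphi_\gamma(I)|\ge2\delta]\le C(\delta)p^{-2}$. A union bound over the $6p$ arcs and the Arzel\`a--Ascoli theorem give tightness.

A subsequential limit $\varphi$ is continuous, weakly monotone and of degree one, and it sends $j/3$ to $e^{2\pi ij/3}$. Suppose it is not injective. Then $\varphi(s)=\varphi(t)$ for two rationals $s\neq t$ outside $\frac13\mathbb Z$. At least two of the points $j/3$ have images different from $\varphi(s)$. These two points, together with $s$ and $t$, are the corners of a box $B$. In a coupling where $\varphi_\gamma\to\varphi$, either $\m_\gamma(B)\to\infty$ or $\m_\gamma(B^\perp)\to\infty$, by \eqref{eq-box} and \eqref{eq-ptolemy}. There are countably many such boxes, so \eqref{eq-UI} and Fatou's lemma show that this has probability zero.
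\end{proof}

\subsection{A characterization of the Schwarzian measure}\label{sec-char}

Losev \cite{Los26} shows that the correlation functions determine the Schwarzian measure among laws on diffeomorphisms. We need a version that assumes no differentiability and uses only rainbows.

\begin{proposition}\label{prop-char}
Let $\varphi$ be a random normalized homeomorphism and let $c>0$. Suppose that for every $n\ge1$ and every measurable $G\ge0$ on $n$-rainbows,
\begin{equation}\label{eq-hyp}
\E\int G\prod_{i=1}^n\m_\varphi(ds_i,dt_i)=c^n\int G\,\Phi_n^{0,\sigma^2}\,d\mathbf s\,d\mathbf t .
\end{equation}
Then $\varphi$ has law $\Sch_\sigma$, and $c=1$.
\end{proposition}
\begin{proof}
The idea is to let one end of every chord approach $0$, so that crossing and nested chords have nearly the same weight. Fix $\eps\in(0,1/2)$ and let $K=[\eps,1-\eps]$. For $\delta<\eps/2$, put $B_\delta=[-\delta,0]\times K$, and define a random measure on $K$ by
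\[
M_\delta(A)=\frac1{c\delta}\,\m_\varphi([-\delta,0]\times A).
\]
Let $f:K\to[0,1]$ be measurable, and put $Y_\delta=\int f\,dM_\delta$. Let $U_n(f)$ be the integral of $\prod_if(t_i)\,\m_\varphi(ds_i,dt_i)$ over the $n$-rainbows with all chords in $B_\delta$.

\medskip\noindent\textbf{Step 1: Uncrossing the chords.} We claim that
\begin{equation}\label{eq-uncross}
e^{-n^2\m_\varphi(B_\delta)}(n!)^2U_n(f)\le(c\delta Y_\delta)^n\le(n!)^2U_n(f).
\end{equation}
Write $(c\delta Y_\delta)^n$ as an integral over $n$ points of $\varphi([-\delta,0])$ and $n$ points of $\varphi(K)$. Label these points so that they form a rainbow $(\mathbf x,\mathbf y)$. Then
\[
(c\delta Y_\delta)^n=n!\int\prod_if(\varphi^{-1}(y_i))\sum_{\pi\in S_n}\prod_i\frac{|dx_i|\,|dy_i|}{|x_i-y_{\pi(i)}|^2},
\]
where the integral is over rainbows. The identity permutation contributes $n!\,U_n(f)$.

Suppose $x',x,y,y'$ are in counterclockwise order. By \eqref{eq-box}, replacing the nested chords $xy$, $x'y'$ by the crossing chords $xy'$, $x'y$ multiplies the weight by
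\[
\exp\big(-2\m([x',x]\times[y,y'])\big)\in\big[e^{-2\m_\varphi(B_\delta)},1\big].
\]
Every permutation is reached from the identity by at most $n^2/2$ such replacements. This proves \eqref{eq-uncross}.

\medskip\noindent\textbf{Step 2: Moments of $Y_\delta$.} The ordered points $s_i\in[-\delta,0]$ range over a set of volume $\delta^n/n!$. By \eqref{eq-hyp} and the continuity in Lemma~\ref{lem-F}, as $\delta\to0$,
\[
\frac{(n!)^2\,\E U_n(f)}{(c\delta)^n}\to\alpha_n(f):=\frac{n!\,\sigma^{4n}}{F_0^0(\sigma^2)}\int_{t_1<\dots<t_n}F_n^0\big(\sigma^2t_1,\sigma^2(t_2-t_1),\dots,\sigma^2(1-t_n)\big)\prod_if(t_i)\,dt_i ,
\]
where the $t_i$ range over $K$. In particular, the upper bound in \eqref{eq-uncross} with $f=1$ gives $\E\,\m_\varphi(B_\delta)^n=O(\delta^n)$ for every $n$. The two bounds in \eqref{eq-uncross} differ by at most $n^2(n!)^2\,\m_\varphi(B_\delta)^{n+1}$, whose mean is $O(\delta^{n+1})$. Therefore
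\[
\lim_{\delta\to0}\E\,Y_\delta^n=\alpha_n(f).
\]

By Lemma~\ref{lem-F}, $\alpha_n(f)\le C^{n+1}(2n+1)!$ for a constant $C=C(\eps,\sigma)$. Hence $\sum_n\alpha_n(f)^{-1/(2n)}=\infty$. This is Carleman's condition for laws on $[0,\infty)$, so at most one such law has these moments. It follows that $Y_\delta$ converges in law, and that the limit depends only on $f$ and $\sigma$.

Let $A_1,\dots,A_p\subset K$ be intervals of positive length. Taking $f$ to be a nonnegative combination of their indicators and using Laplace transforms, we see that $(M_\delta(A_1),\dots,M_\delta(A_p))$ converges in law. The limit is the same for every pair $(\varphi,c)$ satisfying \eqref{eq-hyp}. By Theorem~A, one such pair is a sample from $\Sch_\sigma$ with $c=1$. That sample is a $C^1$ diffeomorphism, so its $M_\delta(A_j)$ converges a.s.\ to a positive number. Hence all coordinates of the common limit are a.s.\ positive.

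\medskip\noindent\textbf{Step 3: Recovering $\varphi$.} Let $\chi$ be the composition of $\varphi$ with the conformal map $\D\to\bbH$ which sends $\varphi(0),\varphi(\frac13),\varphi(\frac23)$ to $\infty,0,1$. Then $\chi$ is an increasing bijection from $(0,1)$ to $\R$, and it determines $\varphi$. We have
\[
\m_\varphi([-\delta,0]\times dt)=\frac{d\chi(t)}{\chi(1-\delta)-\chi(t)} .
\]
Since $\chi(1-\delta)\to\infty$, for $\eps<1/3$ and $[s,t]\subset K$ we get
\[
\lim_{\delta\to0}\frac{M_\delta([s,t])}{M_\delta([\frac13,\frac23])}=\chi(t)-\chi(s)\qquad\text{a.s.}
\]
By Step 2, the joint law of finitely many of these limits is the same as under $\Sch_\sigma$. As $\eps$ is arbitrary and $\chi(\frac13)=0$, the law of $\varphi$ is $\Sch_\sigma$. Comparing \eqref{eq-hyp} with Theorem~A for $n=1$ gives $c=1$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec-end}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
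By Lemmas~\ref{lem-c} and~\ref{lem-tight}, every sequence $\gamma\to0$ has a subsequence along which $c_\gamma\to c\in(0,\infty)$ and $\varphi_\gamma$ converges in law to a normalized homeomorphism $\varphi$. By the Skorokhod representation theorem, we may assume that $\varphi_\gamma\to\varphi$ uniformly a.s. Then $\varphi_\gamma^{-1}\to\varphi^{-1}$ uniformly as well.

Let $G\geq0$ be a continuous, compactly supported function on $n$-rainbows. Assume that there is a box $B$ containing all chords of all rainbows in its support. The integral on the left side of \eqref{eq-exact} equals
\[
\int G(\varphi_\gamma^{-1}(\mathbf x),\varphi_\gamma^{-1}(\mathbf y))\,q_n^\gamma(\mathbf x,\mathbf y)\prod_i\m(dx_i,dy_i).
\]
By Lemma~\ref{lem-q}, it converges a.s.\ to $\int G\prod_i\m_\varphi(ds_i,dt_i)$. It is at most $\|G\|_\infty\m_\gamma(B)^n$, so the expectations converge by \eqref{eq-UI}. By Lemma~\ref{lem-F}, the right side of \eqref{eq-exact} converges to $c^n\int G\,\Phi_n^{0,\sigma^2}$.

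Every rainbow has a neighborhood whose chords all lie in one box. By a partition of unity, the two measures in \eqref{eq-hyp} are therefore locally finite and equal. Proposition~\ref{prop-char} shows that $\varphi$ has law $\Sch_\sigma$ and that $c=1$. Since the original sequence was arbitrary, $\varphi_\gamma$ converges in law to $\Sch_\sigma$, and $c_\gamma\to1$.

Finally, by \eqref{eq-box} the logarithm of the modulus of any cross-ratio of four points is an integer combination of $\m_\gamma(B)$ and $\m_\gamma(B^\perp)$, where $B$ is a box with these corners. So the joint moments converge by \eqref{eq-UI}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exact}]
The identity \eqref{eq-exact} was proved in Section~\ref{sec-induct}, and the convergence of $q_n^\gamma$ is Lemma~\ref{lem-q}. The constant $c_\gamma$ does not depend on $\mu$, and we have just shown that it tends to $1$.
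\end{proof}

\end{document}
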